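\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\tmem}{t_{\mathrm{mem}}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\flux}{flux}
\DeclareMathOperator{\charge}{charge}
\DeclareMathOperator{\lab}{label}

\title{Optimal Self-Correcting Quantum Codes \\ from Encoded Subdivision}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A geometrically local stabilizer code in a $D$-dimensional box of side $L$ has distance $O(L^{D-1})$ and energy barrier $O(L^{D-2})$, and at that distance it encodes $O(L^{D-2})$ qubits.
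Can a code that meets these bounds also protect its information passively at a fixed temperature?
Subdivision codes and layer codes do not, and the self-correcting codes recently found by Yuan lose polylogarithmic factors.
For every $D\ge3$, we construct codes that meet all three bounds up to constants and have memory time $\exp(\Omega(L^{D-2}))$ below a constant temperature, which is again optimal.
The idea is to leave most of the subdivided surfaces unprotected, and to bundle them with nested codes of rate close to one along a sparse network of lines.
Only this network needs costly protection.
We also determine the tradeoff between code dimension and energy barrier.
\end{abstract}

\section{Introduction}

A quantum memory made of matter has to rely on interactions between nearby particles.
This leads to geometrically local codes, in which qubits fill a box of side $L$ in $\ZZ^D$ with bounded density and every check has bounded range.
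Bravyi and Terhal \cite{BT} and Bravyi, Poulin and Terhal \cite{BPT} showed that the dimension $k$, distance $d$ and energy barrier $\cE$ of such a code obey
\[
 d=O(L^{D-1}),\qquad \cE=O(L^{D-2}),\qquad k\,d^{2/(D-1)}=O(L^D).
\]

Good quantum low-density parity-check (qLDPC) codes \cite{PK,DHLV} brought these bounds within reach.
Portnoy \cite{Por} matched $k$ and $d$ up to polylogarithms.
Lin, Wills and Hsieh \cite{LWH} subdivided a good code directly and matched all three parameters, given an embedding theorem announced in their paper.
Layer codes match them for $D=3$ \cite{WB}, for $D=4,5$ \cite{YB}, and now for every $D$ \cite{Yopt}.

However, subdivision and layer codes are made of large sheets of surface code.
An excitation in a sheet costs constant energy and gains entropy $\Theta(\log L)$.
As Lin, Wills and Hsieh anticipated, their codes thermalize in polynomial time, and so do layer codes \cite{Bas,Yopt}.
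Balasubramanian, Davydova and Lin \cite{BDL} built the first self-correcting memory in three dimensions.
Yuan \cite{Yalm} then obtained self-correction with dimension, distance and log-lifetime optimal up to polylogarithms.
Whether these losses can be avoided is posed as an open problem in \cite[Section I.C]{Yopt}.
We show that they can.

\subsection{Main Contributions}

Let $\tmem$ be the memory time of the whole logical register at inverse temperature $\beta$.
We use the standard thermal encoding, as in \cite{BDL,Yalm}, and recall it in Section~\ref{sec:thermal}.

\begin{theorem}\label{thm:main}
For every $D\ge3$ there are constants $c,\beta_0>0$ and an infinite family of geometrically local CSS codes, in boxes of side $O(L)$ in $\ZZ^D$, with
\[
 k\ge cL^{D-2},\qquad d\ge cL^{D-1},\qquad \cE\ge cL^{D-2},\qquad
 \tmem\ge\exp(c\beta L^{D-2})\quad\text{for all }\beta\ge\beta_0 .
\]
\end{theorem}

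The number of qubits is $n=O(L^D)$, so the first three bounds are those of \cite[Theorem 1.1]{LWH}.
The memory time improves from polynomial to exponential in the energy barrier.
In three dimensions, $\Theta(L)$ qubits are stored at distance $\Theta(L^2)$ for time $\exp(\Theta(L))$.
Our proof does not use the embedding theorem announced in \cite{LWH}.

Stacking copies extends the result to larger code dimension.

\begin{corollary}\label{cor:tradeoff}
Let $R\le L$ be one of the sizes in Theorem~\ref{thm:main}, with $R^{D-2}\ge\ln L$.
A box of side $O(L)$ holds a geometrically local code with $k=\Omega(L^D/R^2)$, $d=\Omega(R^{D-1})$, $\cE=\Omega(R^{D-2})$ and, below a constant temperature, $\ln\tmem=\Omega(\beta R^{D-2})$.
\end{corollary}

For this $k$, the distance is optimal by \cite{BPT}.
Appendix~\ref{sec:upper} shows that $\cE$ and, at fixed temperature, $\ln\tmem$ are optimal too.
In particular it answers, for quantum codes, the question in \cite{LWH} about the tradeoff between $k$ and $\cE$.

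\subsection{Construction and Proof Overview}

The known route to self-correction is to thicken the whole code repeatedly.
Each round makes excitations more expensive and loses a constant factor in $k/L^{D-2}$.
Overcoming an entropy of $\log L$ takes about $\log\log L$ rounds, which produces the polylogarithmic losses.

We thicken only a small part of the code.
Start with many parallel copies of a subdivided good code, so that each triangle carries a bundle of sheets.
Along the boundary of each triangle, insert a wall that encodes the bundle in a small CSS code.
If the wall holds, a net excitation inside the triangle is visible from outside only when many sheets are excited.
Now split the bundle and the triangle into smaller ones, and repeat.
The redundancies of the small codes are summable, so the total area grows by only a constant factor.

The walls must be made to hold, and this is expensive.
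But they are one-dimensional, and staggering them makes them polynomially sparse at every scale.
Our localization theorem (Theorem~\ref{thm:local}) makes any complex with this sparsity geometrically local, while strengthening each check by a power of its scale.

The analysis must also avoid a constant loss per level.
One failure of a high-rate code can corrupt many logical sheets, so we do not count corrupted sheets.
We measure an excitation by the least weight of a representative in the fully concatenated code.
This quantity passes from level to level with no loss (Lemma~\ref{lem:cost}).

\subsection{Comparison}

Table~\ref{tab} lists the proved parameters.
Yuan's construction keeps two advantages: it is explicit, and it has a linear-time decoder.
Ours makes random choices and has very large constants, and we make no claim about decoding time.

\begin{table}[ht]
\centering\small
\caption{Orders of the proved parameters at fixed low temperature. Here $\epsilon>0$ is arbitrary.}\label{tab}
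\begin{tabular}{lccc}
\toprule
 & $k$ & $d$ & $\ln\tmem$\\
\midrule
Subdivision$^*$ \cite{LWH}, layer codes \cite{WB,Yopt} & $L^{D-2}$ & $L^{D-1}$ & $O(\log L)$\\
Balasubramanian et al.\ \cite{BDL}, $D=3$ & $1$ & $L^{\Omega(1)}$ & $L^{\Omega(1)}$\\
Yuan \cite[Corollary 13]{Yalm} & $L^{D-2}/\log^{2+\epsilon}L$ & $L^{D-1}/\log^{\frac{D-1}{D-2}+\epsilon}L$ & $L^{D-2}/\log^{1+\epsilon}L$\\
This paper & $L^{D-2}$ & $L^{D-1}$ & $L^{D-2}$\\
\bottomrule
\end{tabular}

\smallskip
$^*$Using the announced embedding theorem.
\end{table}

\subsection{Related Work}

\paragraph*{Self-correcting memories}
The link between rare bad syndromes and memory time comes from \cite{AHHH,CLBT}.
The rounds in Section~\ref{sec:local} follow the four steps outlined in \cite{BDL}: perturbation, subdivision, thickening and degree reduction.
Yuan \cite{Yone} showed how to make an arbitrary code self-correcting, and proved Lemma~\ref{lem:gibbs}.
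The new feature of Section~\ref{sec:local} is that different parts of the input undergo different numbers of rounds.

\paragraph*{Embedding and concatenation}
Replacing the elements of a code by cell complexes is a common technique \cite{LWH,LLH,Yuni,Yalm}.
Random piecewise linear embeddings are from \cite{GG,Por}, and our degree reduction adapts the coning constructions of \cite{FH,Has}.
Concatenation with summable redundancy was used by Yamasaki and Koashi \cite{YK} for constant-overhead fault tolerance.
The clustering of low-energy errors in Section~\ref{sec:final} is as in \cite{ABN}.

\subsection{Further Directions}

\paragraph*{Explicit Codes with Fast Decoders?}
Can the inner codes and the embedding be chosen explicitly, so that decoding takes linear time?

\paragraph*{Initialization?}
Our lifetime bound starts from a thermal syndrome.
Does it also hold when the system starts in a ground state?

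\section{Preliminary}

\subsection{Chain Complexes and CSS Codes}

A \emph{complex} $X$ consists of finite sets $X(0),X(1),X(2)$, the \emph{elements} of grade $0,1,2$, and linear maps $C^0\xrightarrow{\delta}C^1\xrightarrow{\delta}C^2$ with $\delta\delta=0$, where $C^i=\FF^{X(i)}$.
We use $x,q,z$ for elements of the three grades, and identify vectors with their supports.
Write $y\to y'$ if the corresponding entry of $\delta$ is $1$, and $\le$ for the partial order that these arrows generate.
The arrows form the Tanner graph, to which adjacency, degree and graph distance refer.
Cocycles, coboundaries and cohomology in grade $1$ are $Z^1$, $B^1$ and $H^1$.
The transpose $X^T$ reverses grades and arrows, and its differential is $\partial=\delta^T$.

In the CSS code $Q(X)$, the elements of grade $1$ are qubits and the others are checks.
A bit-flip error is a vector $e\in C^1$, with syndrome $\delta e$.
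Phase errors are described in the same way by $X^T$.
We call these the two \emph{sectors}.
The code dimension is $k=\dim H^1$.
The distance $d$ is the least weight in $Z^1\setminus B^1$, over both sectors.
The energy barrier $\cE$ is the least $h$ such that, in one of the sectors, single flips lead from $0$ to $Z^1\setminus B^1$ with syndrome weight at most $h$ throughout.

A code is \emph{geometrically local} if its elements are placed in $\ZZ^D$ with $O(1)$ elements per site and with adjacent elements at distance $O(1)$.
Spatial distances use the maximum norm, and $D\ge3$ is fixed.

\subsection{Memory Time and Sparse Syndromes}\label{sec:thermal}

The energy of a Pauli error is its number of violated checks.
The bath applies each single-qubit Pauli at a rate of at most $1$.
The rates depend only on the current syndrome and satisfy detailed balance at inverse temperature $\beta$.
This covers the Davies dynamics with single-qubit Pauli couplings \cite{AHHH,CLBT}.
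The Gibbs measure, proportional to $\exp(-\beta|\sigma|)$ on attainable syndromes $\sigma$, is stationary and is a product over the two sectors.

A decoder assigns to each syndrome $\sigma$ an error $e_\sigma$ with that syndrome.
To encode, we apply $e_\sigma$ to a code state, with $\sigma$ drawn from the Gibbs measure.
At time $\tau$ we measure the syndrome $\sigma'$ and apply $e_{\sigma'}$.
The memory \emph{fails} if the total operator applied is not a stabilizer.
Otherwise the state of all $k$ qubits is recovered exactly.
The memory time $\tmem$ is the first time at which the failure probability reaches $1/10$, for the best decoder.

A random set $\sigma$ is \emph{$w$-sparse} if $\Pr[S\subseteq\sigma]\le\exp(-w(S))$ for every set $S$, where $w(S)=\sum_{z\in S}w(z)$.

\begin{lemma}[{\cite[Lemma 22]{Yone}}]\label{lem:gibbs}
In each sector, the Gibbs syndrome is $\beta$-sparse.
\end{lemma}
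\begin{proof}
Let $B_S$ be the space of attainable syndromes that vanish on $S$.
Take the attainable syndromes containing $S$, if there are any, and erase $S$ from each.
The result is a coset of $B_S$.
The function $\exp(-\beta|\cdot|)$ has nonnegative Fourier coefficients, so its sum over this coset is at most its sum over $B_S$.
That sum is at most the partition function.
\end{proof}

\begin{lemma}\label{lem:transfer}
Let $\sigma'$ be $w'$-sparse with $w'\ge0$.
Suppose $z\in\sigma$ implies $|\sigma'\cap N(z)|\ge t(z)$, for fixed sets $N(z)$ and positive integers $t(z)$.
If each $y$ lies in at most $\kappa(y)$ of these sets, then $\sigma$ is $w$-sparse with
\[
 w(z)=t(z)\Big(\min_{y\in N(z)}\frac{w'(y)}{\kappa(y)}-\ln|N(z)|\Big).
\]
\end{lemma}
\begin{proof}
If $S\subseteq\sigma$, then for each $z\in S$ the set $\sigma'$ contains some $T_z\subseteq N(z)$ of size $t(z)$.
There are at most $\prod_z|N(z)|^{t(z)}$ choices, and $w'(\bigcup_zT_z)\ge\sum_z\sum_{y\in T_z}w'(y)/\kappa(y)$.
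Take a union bound.
\end{proof}

\subsection{Good Quantum LDPC Codes}

We need good codes with small-set boundary and coboundary expansion.
Write $|u|_B$ for the least weight in $u+B^1$.

\begin{theorem}[{\cite{DHLV}; see \cite[Section 2.4]{LWH}}]\label{thm:good}
There are $\alpha>0$ and an infinite family of bounded-degree complexes $X$, with $N$ elements and $\dim H^1=\Omega(N)$, such that in both sectors
\begin{equation}\label{eq:sse}
 |u|_B\le\alpha N\quad\Longrightarrow\quad\alpha|u|_B\le|\delta u| \qquad (u\in C^1).
\end{equation}
\end{theorem}

\subsection{Reductions, Replacement and Subdivision}\label{sec:replace}

A \emph{reduction} from $X'$ to $X$ is a map $\Phi:C^1(X')\to C^1(X)$, possibly nonlinear, with two properties.
First, $\Phi(e+c)=\Phi(e)+\Phi(c)$ for every cocycle $c$.
Second, $\Phi$ preserves cocycles and coboundaries and induces an isomorphism on $H^1$.
Reductions compose, and $\delta\Phi(e)$ depends only on $\delta e$.

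A \emph{replacement} of $X$ assigns a nonempty finite cell complex $R_y$ to each element, and a map $\phi_{yy'}:R_{y'}\to R_y$ to each arrow $y\to y'$.
Each map is an inclusion or a map to a one-point complex.
We require that:
\begin{itemize}
\item $R_z$ is a set of points, $R_q$ is a connected graph, and $R_x$ is connected of dimension at most $2$ with $H^1(R_x;\FF)=0$;
\item $\sum_{q:\,x\to q\to z}\phi_{qz}^*\phi_{xq}^*=0$ for all $x,z$.
\end{itemize}
The new complex $X'$ has an element $(y,\tau)$, a \emph{child} of $y$, for each cell $\tau$ of $R_y$.
Its grade is the grade of $y$ plus $\dim\tau$.
With $\delta_R$ the cellular coboundary, the differential is
\[
 (\delta f)_{y'}=\delta_Rf_{y'}+\sum_{y\to y'}\phi_{yy'}^*f_y .
\]
It squares to zero, by the second requirement and because pullback commutes with $\delta_R$.

\begin{lemma}\label{lem:replace}
There are linear reductions $\Phi$ from $X'$ to $X$ and $\Psi$ from $X'^T$ to $X^T$ with the following properties.
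If $z\in\delta\Phi(e)$, then $\delta e$ contains a child of some $y\le z$.
If $x\in\partial\Psi(e)$, then $\partial e$ contains a child of $x$.
\end{lemma}
\begin{proof}
Let $F:X\to X'$ repeat the value at $y$ on all vertices of $R_y$.
This is an injective chain map.
Choose a root in each $R_x$ and $R_q$, and a spanning tree in each $R_x$.
Given $e\in C^1(X')$, let $f_x(v)$ be the sum of $e_x$ along the tree path from the root to $v$.
Put
\[
 e'=e+\delta f,\qquad \Phi(e)(q)=e'_q(\text{root}).
\]
If $\delta e$ vanishes on the children of $x$, then $e'_x=0$, because $H^1(R_x)=0$.
If it vanishes on the children of all $y\le q$, then $e'_q$ is constant.
If it vanishes on the children of all $y\le z$, then $\delta\Phi(e)(z)=0$.

In particular, every cocycle has the form $Fu+\delta f$ with $u$ a cocycle.
Also $\Phi F$ is the identity, and $\Phi(\delta f)$ is the coboundary of the root values of $f$.
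So $\Phi$ and $F$ induce inverse isomorphisms on $H^1$.
Finally, take $\Psi=F^T$, which sums over the vertices of each $R_y$ and commutes with $\partial$.
\end{proof}

If $U$ is an upward closed set of elements, we can apply a replacement \emph{on $U$} by changing $R_y$ to a point for all $y\notin U$.
This is still a replacement, since for $x\notin U$ the second requirement is a sum of an even number of equal terms.

Our first example is a version of subdivision.
The order complex $|X|$ has one simplex for each chain of the partial order.
Let $|X|_T$ be obtained by cutting every edge into $T$ edges and every triangle into $T^2$ triangles.
Its vertices $\xi$ have barycentric coordinates $\lambda_y(\xi)\in\frac1T\ZZ$, one of which is at least $1/3$.

The \emph{$T$-subdivision} of $X$ takes $R_y$ to be the part of $|X|_T$ spanned by the elements $y'\ge y$.
This is a cone with apex $y$, and the maps are the inclusions.
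We root $R_y$ at $y$, and include the segments $[x,q]$ in the spanning tree of $R_x$.
Then $\Phi(e)(q)$ and $\Psi(e)(q)$ read only entries of $e$ that lie on the Tanner edges at $q$.

\section{Construct Self-Correcting Codes through Encoded Subdivision}

We first build a complex whose interactions have many different ranges.
The next definition specifies how rare the long ones must be.

\begin{definition}\label{def:multi}
A complex $Y$ with positions $\pi:Y\to\RR^D$ and scales $\ell:Y\to[1,\infty)$ is \emph{$A$-multiscale} if:
\begin{itemize}
\item[(M1)] all degrees are at most $A$;
\item[(M2)] adjacent elements satisfy $\ell(y')\le A\ell(y)$ and $|\pi(y)-\pi(y')|\le A\ell(y)$;
\item[(M3)] for every $R\ge1$, every cube of side $R$ contains at most $AR^{D-9/4}$ elements with scale in $[R,2R]$.
\end{itemize}
\end{definition}

\begin{theorem}[Localization]\label{thm:local}
Let $Y$ be $A$-multiscale with largest scale $\ell_{\max}$.
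There are a geometrically local complex $\wh Y$, within distance $O(\ell_{\max})$ of $\pi(Y)$, and in each sector a reduction $\Phi$ from $\wh Y$ to $Y$, such that:
\begin{itemize}
\item[(a)] $\Phi(e)(q)$ depends only on the entries of $e$ within distance $O(\ell_{\max})$ of $\pi(q)$;
\item[(b)] if $e$ is random, $\delta e$ is $\beta$-sparse and $\beta\ge\beta_1$, then $\delta\Phi(e)$ is $w$-sparse with $w(z)=c_1\beta\,\ell(z)^{1/20}$.
\end{itemize}
All constants, including $c_1,\beta_1>0$, depend only on $A$ and $D$.
\end{theorem}

We prove this in Section~\ref{sec:local}.
The rest of the present section constructs $Y$.

\subsection{Parameters and Nested Inner Codes}

Set
\[
 b=2^{D-1},\quad \nu=2^{20D+1},\quad p=2^{10D^2},\qquad
 m_i=b^i,\quad \ell_i=\nu^i,\quad P_i=p^{i+1},\quad n_i=(p/\nu)^i .
\]
At level $i$, a triangle will have size $O(P_i)$, carry $\Theta(m_i)$ sheets, and have a wall of scale $\ell_i$ with $n_i$ edges per side.
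We will use
\begin{equation}\label{eq:params}
 \nu\mid p,\qquad \nu^D=2bp^2,\qquad 4\le b\le\nu^{1/20},\qquad 2b^3p/\nu\le\nu^{D-9/4}.
\end{equation}
The last inequality follows from $2b^3\le\nu^{1/4}$, $p\le\nu^{D/2}$ and $D\ge3$.

Take $X$ from Theorem~\ref{thm:good} with $N$ large.
Let $r$ be the largest integer with $P_r^{2(D-2)}\le N$, and put $T=\lceil(Nm_r)^{1/(D-2)}/P_r\rceil$ and $L=TP_r$.
Then
\begin{equation}\label{eq:size}
 T\ge P_r,\qquad L^{D-2}=\Theta(Nm_r),\qquad \ln L=\Theta(r).
\end{equation}

The inner code at level $i$ is a pair of subspaces $B_i\subseteq Z_i\subseteq\FF^{m_i}$.
Its logical spaces are $V_i=Z_i/B_i$ and $V_i^*=B_i^\perp/Z_i^\perp$.
In either space, $\|v\|$ denotes the least weight of a representative of $v$.
Let $d_i$ be the least norm of a nonzero vector in the two spaces.

\begin{lemma}\label{lem:inner}
There are inner codes for $0\le i\le r$, with $B_0=0$ and $Z_0=\FF$, such that
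\[
 B_{i-1}^{\oplus b}\subseteq B_i\subseteq Z_i\subseteq Z_{i-1}^{\oplus b},\qquad
 \dim V_i\ge m_i/2,\qquad d_i=\Omega(2^i),\qquad d_r\ge m_r/100 .
\]
\end{lemma}
\begin{proof}
This is a Gilbert--Varshamov argument.
Given a target $g$, let $J$ be the number of words of length $m_i$ and weight at most $g$, and let $h=\lceil\log_2J\rceil+2$.
In $V_{i-1}^{\oplus b}$, choose a uniformly random subspace of codimension $h$, and a uniformly random $h$-dimensional subspace of it.
Let $Z_i$ and $B_i$ be their preimages.
A fixed nonzero vector lies in the first subspace with probability at most $2^{-h}$.
A fixed nonzero functional vanishes on the second with probability at most $2^{-h}$.
Since $2J\cdot2^{-h}<1$, some choice has $d_i>g$.
This step lowers the rate $\dim V_i/m_i$ by $2h/m_i$.

For $i\le i_0$, take direct sums with no new constraint.
For $i_0<i<r$, take $g=2^i$.
The loss is $O(i2^{-i})$, and these losses sum to at most $1/4$ for a large constant $i_0$.
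For $i=r$, take $g=m_r/100$.
The loss is at most $1/4$, as the binary entropy of $1/100$ is below $0.1$.
\end{proof}

\subsection{Fillings}

Let $S$ be a cycle graph and $V$ a vector space with a basis.
Let $C(S;V)$ consist of $\dim V$ copies of the cochain complex of $S$, in grades $0$ and $1$.
Write $1_S\otimes v$ for the constant $0$-cochain with value $v$.

\begin{definition}
A \emph{filling} of $(S,V)$ is a complex $\cF$ that contains $C(S;V)$ as a downward closed set of elements and satisfies:
\begin{itemize}
\item[(F1)] $H^1(\cF)=0$;
\item[(F2)] every $1_S\otimes v$ extends to a $0$-cochain of $\cF$ with zero coboundary.
\end{itemize}
The elements outside $C(S;V)$ are \emph{interior}.
For $e\in C^1(\cF)$, let $\flux(e)\in V$ be the sum of $e$ over the edges of $S$, and let $\charge(e)\in V^*$ be the functional $v\mapsto\langle e,\delta(1_S\otimes v)\rangle$.
\end{definition}

The simplest filling is a \emph{face}, whose interior consists of $\dim V$ checks that measure the flux.
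Any other filling can stand in for it.

\begin{lemma}\label{lem:glue}
Suppose a complex $K$ contains some faces, as downward closed sets with disjoint interiors.
Form $K'$ by exchanging each of these interiors for the interior of another filling with the same boundary.
There are reductions $\Phi$ from $K'$ to $K$ and $\Psi$ from $K'^T$ to $K^T$ such that:
\begin{itemize}
\item $\Phi(e)=e|_K$. Its syndrome is $\flux(e)$ on each exchanged face, and agrees with $\delta e$ elsewhere.
\item $\Psi(e)$ differs from $e|_K$ only on the boundary edges. Its syndrome is $(\partial e)|_K$ plus, for each filling, $\charge(e)$ placed at a fixed boundary vertex.
\end{itemize}
\end{lemma}
\begin{proof}
Restriction preserves coboundaries.
It preserves cocycles because, by (F1), a cocycle has zero flux.
Conversely, a cocycle of $K$ restricts on each boundary to the coboundary of some $f$ on $S$, so it extends into the filling as $\delta f$.
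Suppose next that a cocycle of $K'$ vanishes on $K$.
On each filling it equals $\delta f$ with $f$ constant on $S$, and by (F2) we may take $f=0$ on $S$.
So it is a coboundary.
Hence $\Phi$ is a reduction.

For each filling, let $e^\circ$ be the interior part of $e$.
The $0$-chain $(\partial e^\circ)|_S$ has total $\charge(e)$.
Fix a vertex $v_0$ of $S$, and choose linearly in $e$ a chain $\gamma$ on $S$ with $\partial\gamma=(\partial e^\circ)|_S+\charge(e)v_0$.
Let $\Psi(e)$ be $e|_K$ plus all these chains.
Its syndrome is as stated.

If $\partial e=0$, then every charge vanishes, because by (F2) $\delta(1_S\otimes v)$ is the coboundary of an interior cochain.
Then $\Psi(e)$ is a cycle, and each $e^\circ+\gamma$ is a cycle of its filling.
By (F1), the latter is orthogonal to all cocycles.
Therefore $\langle e,c\rangle=\langle\Psi(e),\Phi(c)\rangle$ for every cocycle $c$.
So $\Psi$ preserves boundaries and induces the inverse transpose of the isomorphism induced by $\Phi$.
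\end{proof}

A wall is made of collars, which change the space carried by the boundary.
Let $\cF$ be a filling of $(S,W)$, let $\iota:V\to E$ be injective, and let $\rho:W\to E$ be surjective.
To add a \emph{collar}, we add an outer circle $C(S;V)$ and an annulus, which is $C(S;E)$ with its grades raised by one.
The differential also maps the outer circle to the annulus by $\iota$, and the inner circle $C(S;W)$ to the annulus by $\rho$.

\begin{lemma}\label{lem:collar}
The result is a filling of $(S,V)$.
If $\delta e$ vanishes on the annulus, then $\iota(\flux_{\rm out})=\rho(\flux_{\rm in})$.
If $\partial e$ vanishes on the inner circle, then $\charge_{\rm out}=\eta\circ\iota$ and $\charge_{\rm in}=\eta\circ\rho$ for some $\eta\in E^*$.
\end{lemma}
\begin{proof}
For (F2), choose $w$ with $\rho w=\iota v$ and extend $1_S\otimes w$ into $\cF$.
For the flux identity, sum the checks of the annulus around $S$.

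For (F1), take a cocycle and add a coboundary so that it vanishes on $\cF$.
Its outer flux is zero because $\iota$ is injective, so we can also clear the outer circle.
What remains is a constant $\rho w$ on the annulus.
This is the coboundary of the extension of $1_S\otimes w$ into $\cF$.

Finally, let $\eta$ be the sum of $e$ over the qubits of the annulus.
The outer charge is $\eta\circ\iota$ by definition.
The sum of $\partial e$ over the inner circle is $\charge_{\rm in}+\eta\circ\rho$.
\end{proof}

\subsection{Full Construction}

We define a filling $\cF_i$ of $(S_i,V_i)$, where $S_i$ is a cycle with $3n_i$ edges.
The filling $\cF_0$ is a face.
For $i\ge1$ there are two steps.

\paragraph{Step 1: Subdivide.}
Cut a triangle into $p^2$ small triangles, and cut each small side into $n_{i-1}$ edges.
The outer boundary now has $3\nu n_i$ edges.
Divide it into runs of $\nu$ edges, close each run with a new outer edge, and fill in the resulting $(\nu+1)$-gon.
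This gives a disc with boundary $S_i$.
Take its cochain complex with coefficients in $V_{i-1}$, and exchange each small triangle for a copy of $\cF_{i-1}$.
The result is a filling of $(S_i,V_{i-1})$: (F1) follows from Lemma~\ref{lem:glue}, and constants extend piece by piece.
The direct sum of $b$ such discs is a filling of $(S_i,W)$, where $W=V_{i-1}^{\oplus b}$.

\paragraph{Step 2: Add the wall.}
Let $E=Z_{i-1}^{\oplus b}/B_i$, with the natural injection $\iota:V_i\to E$ and surjection $\rho:W\to E$.
A single collar would have large degree, so we factor it.
Choose bases of $V_i$ and $E$ in which $\iota$ is a coordinate inclusion.
By Gaussian elimination, $\rho$ is a product of $O(m_i^2)$ elementary matrices followed by a coordinate projection.
Add one collar for each elementary matrix, with the identity as its injection.
Then add one collar for $\iota$ and the projection.
By composition, the two identities of Lemma~\ref{lem:collar} hold for the whole wall, with these $\iota$ and $\rho$, whenever its interior checks are satisfied.

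\medskip
The $bp^2$ copies of $\cF_{i-1}$ are the \emph{subfillings} of $\cF_i$.
Its \emph{own elements} are the interior elements that are not interior to a subfilling.
There are $O(m_i^3n_i)$ of them.

Now take the $T$-subdivision of $X$, and cut every edge of $|X|_T$ further into $n_r$ edges.
This is still a replacement, which we call $X'$.
Let $K=X'\otimes V_r$, that is, $\dim V_r$ copies of $X'$.
Each triangle in each $R_x$ gives a face of $K$ with boundary $(S_r,V_r)$.
Exchange all these faces for copies of $\cF_r$, and call the result $Y$.
The elements retained from $K$ form the \emph{skeleton}.

Give scale $\ell_r$ to the skeleton, and scale $\ell_i$ to the own elements of each level-$i$ filling.
Our code is $Q(\wh Y)$, where $\wh Y$ comes from Theorem~\ref{thm:local} with the positions chosen next.

\section{Properties of the Code}

\subsection{Geometric Locality and Dimension}

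\begin{lemma}\label{lem:geometry}
There are constants $A,\varepsilon>0$ and positions in a box of side $O(L)$ that make $Y$ an $A$-multiscale complex.
Moreover, for every cube of side $\varepsilon L$, at most $\alpha N$ Tanner edges of $X$ carry a skeleton element within distance $\varepsilon L$ of that cube.
\end{lemma}
\begin{proof}
\textbf{Step 1: Place the vertices of $|X|_T$.}
For each element $y$ of $X$, choose $U_y,U'_y$ independently and uniformly in $[0,T]^D$.
Let $\mathbf e_y$ be zero, the first coordinate vector, or the second, according to the grade of $y$.
Define, with coordinatewise rounding,
\[
 f(\xi)=\Big\lfloor\sum_y\lambda_y(\xi)(10T\mathbf e_y+U_y)\Big\rfloor,\qquad
 g(\xi)=\Big\lfloor\sum_y\lambda_y(\xi)U'_y\Big\rfloor,\qquad
 \pi(\xi)=P_rf(\xi)+\ell_rg(\xi)\in\ell_r\ZZ^D .
\]
Along an edge of $|X|_T$, $f$ changes by at most $11$ and $g$ by at most $1$.

The map $\pi$ is injective on each simplex of $|X|$.
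Indeed, let $a/T$, with $a\ge1$, be the largest difference between the coordinates $\lambda_q,\lambda_z$ of two of its vertices.
Then $f$ differs by at least $7a$, while $g$ differs by at most $2a$.

One coordinate of $\xi$ is at least $1/3$.
So the independent vectors $f(\xi)$ and $g(\xi)$ each take any given value with probability at most $(3/T)^D$.
The event $\pi(\xi)=o$ fixes $g(\xi)$ modulo $P_r/\ell_r$.
This leaves $O((T\ell_r/P_r)^D)$ values, each of which determines $f(\xi)$.
The event therefore has probability $O((\ell_r/L)^D)$.
By \eqref{eq:params} and \eqref{eq:size}, the expected number of vertices at $o$ is
\[
 O\Big(NT^2\frac{\ell_r^D}{L^D}\Big)=O\Big(\frac{N\,2^rm_rp^{2r}}{P_r^2L^{D-2}}\Big)=O(2^r).
\]
Color the simplices of $|X|$ with $O(1)$ colors so that simplices of one color share no vertex.
Within a color, their contributions are independent indicators.
By the Chernoff bound, the count at $o$ is $O(2^r)$ except with probability $O(2^{-2^r})$.
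There are $\exp(O(r))$ relevant points, so with probability $1-o(1)$ all counts are $O(2^r)$.

The image of a Tanner edge stays within $O(P_r+T\ell_r)=o(L)$ of the segment joining the points $P_r(10T\mathbf e_y+U_y)$ at its two ends.
Consider $O(1/\varepsilon)$ evenly spaced points on this segment.
Each falls in a given cube of side $O(\varepsilon L)$ with probability $O(\varepsilon^D)$, so the segment meets such a cube with probability $O(\varepsilon^{D-1})$.
For fixed $\varepsilon$, the same coloring argument shows that, with probability $1-o(1)$, every cube of the $\varepsilon L$-grid meets $O(\varepsilon^{D-1}N)$ segments.
Fix a small $\varepsilon$ and an outcome with both properties.

\textbf{Step 2: Place the skeleton.}
Orient each edge $\xi\xi'$ of $|X|_T$.
Put its extra vertices at $\pi(\xi)+\frac j{n_r}P_r(f(\xi')-f(\xi))$ for $0<j<n_r$.
Put each skeleton element at a vertex of its cell.
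Step 1 now gives the last assertion of the lemma.
Every skeleton position is some $\pi(\xi)$ plus one of $O(n_r)$ fixed offsets.
So a cube of side $\ell_r$ contains $O(2^rm_rn_r)$ skeleton elements.

\textbf{Step 3: Place the fillings.}
Each level-$i$ filling receives an anchor $o\in\ell_i\ZZ^D$ and a shape $(u,v)$, where $u,v\in\{-11,\dots,11\}^D$.
We map its underlying triangle affinely onto the possibly degenerate triangle with corners $o$, $o+P_iu$, $o+P_iv$.
Each own element goes to the image of a vertex of its cell, in the disc or on $S_i$.
For a constant integer $M$, we maintain:
\begin{equation}\label{eq:anchors}
 \text{at most $2^iM$ fillings of level $i$ have any given anchor and shape.}
\end{equation}
A triangle $\xi_0\xi_1\xi_2$ of $|X|_T$ gets the anchor $\pi(\xi_0)$ and the shape $(f(\xi_1)-f(\xi_0),f(\xi_2)-f(\xi_0))$.
Its corners are within $\ell_r$ of the points $\pi(\xi_j)$, and \eqref{eq:anchors} holds for $i=r$ by Step 1.

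The small triangles of a level-$i$ filling have shapes $\pm(u,v)$.
Their anchors lie in $o+P_{i-1}\ZZ^D\subseteq\ell_i\ZZ^D$.
We treat these as provisional anchors for the subfillings.
Fix a provisional anchor $o'$ and a shape.
Each of the $p^2$ places in the parent triangle then determines the anchor and shape of the parent.
So the number of subfillings with these data is at most
\[
 bp^2\cdot2^iM=\nu^D\cdot2^{i-1}M .
\]
Distribute them evenly over the $\nu^D$ anchors in $o'+\ell_{i-1}\{0,\dots,\nu-1\}^D$.
These sets are disjoint for different $o'$, so \eqref{eq:anchors} holds at level $i-1$.

\textbf{Step 4: Check the conditions.}
Degrees are bounded, since all collar matrices have at most two entries per row and column.
Adjacent elements belong to equal or consecutive levels.
An edge at level $i$ has length $O(P_i/n_i)=O(\ell_i)$, and a subfilling is shifted by at most $\ell_i$.
This proves (M1) and (M2), and shows that everything lies in a box of side $O(L)$.

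For a given shape, the own elements sit at $O(m_i^3n_i)$ fixed offsets from the anchor, counted with multiplicity.
By \eqref{eq:anchors} and \eqref{eq:params}, the number of elements of scale $\ell_i$ in a cube of side $\ell_i$ is
\[
 O(2^im_i^3n_i)=O\big((2b^3p/\nu)^i\big)=O(\ell_i^{D-9/4}).
\]
This is (M3).
\end{proof}

Since $\ell_r=o(L)$, the code $Q(\wh Y)$ is geometrically local in a box of side $O(L)$.
In either sector, Theorem~\ref{thm:local} and Lemmas~\ref{lem:glue} and~\ref{lem:replace} give reductions
\[
 \wh Y\longrightarrow Y\longrightarrow X'\otimes V_r\longrightarrow X\otimes V_r .
\]
Call the composite $\Gamma$.
It has $\dim V_r$ components, each with values in $C^1(X)$.
In particular,
\[
 k=\dim V_r\cdot\dim H^1(X)=\Omega(m_rN)=\Omega(L^{D-2}).
\]
The last two reductions together read, at $q$, only skeleton entries on the Tanner edges at $q$.
So Theorem~\ref{thm:local}(a) and Lemma~\ref{lem:geometry} imply:
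\begin{equation}\label{eq:lipschitz}
 \text{if $e+e'$ lies in a cube of side $\varepsilon L$, each component of $\Gamma(e)+\Gamma(e')$ has weight at most $\alpha N$.}
\end{equation}

\subsection{Bad Syndromes Are Rare}

Fix a sector and an error on $Y$.
The \emph{cost} $a(\cF)$ of a filling is the norm of its flux in the bit-flip sector, and the norm of its charge in the phase sector.
At level $i$, the cost is either $0$ or between $d_i$ and $m_i$.

\begin{lemma}\label{lem:cost}
If no own check of $\cF$ is violated, then $a(\cF)\le\sum_{\cF'}a(\cF')$, summed over the subfillings of $\cF$.
\end{lemma}
\begin{proof}
At level $0$ both sides vanish.
Let $\cF$ have level $i\ge1$.

In the bit-flip sector, the flux $w_j\in V_{i-1}$ of the $j$th disc is the sum of the fluxes of its subfillings.
The wall gives $\iota(\flux)=\rho(w_1,\dots,w_b)$.
This says that concatenating representatives of the $w_j$ yields a word of $Z_i$ that represents the flux of $\cF$.
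Hence $a(\cF)\le\sum_j\|w_j\|\le\sum_{\cF'}a(\cF')$.

In the phase sector, pair the error with the coboundary of a constant on all vertices of the $j$th disc, extended by zero into the subfillings.
The result is the sum of the charges of the subfillings.
It is also the charge $\chi_j\in V_{i-1}^*$ of the disc, since the inner vertices are satisfied.
The wall gives a functional $\eta$ on $Z_{i-1}^{\oplus b}/B_i$ that pulls back to $(\chi_1,\dots,\chi_b)$ and restricts to the charge of $\cF$.
So concatenating representatives of the $\chi_j$ yields a word of $B_i^\perp$ that represents this charge.
The same inequality follows.
\end{proof}

From now on, $\delta$ denotes the syndrome map of the chosen sector.
Call $u\in C^1(X)$ \emph{light} if $|\delta u|\le\alpha^2N/4$.
An error $e$ on $\wh Y$ is \emph{good} if all components of $\Gamma(e)$ are light, and \emph{bad} otherwise.
This depends only on the syndrome of $e$.

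\begin{theorem}\label{thm:rare}
There are constants $c_2,\beta_2>0$ such that, if $\beta\ge\beta_2$ and $\delta e$ is $\beta$-sparse, then
\[
 \Pr[e\text{ is bad}]\le\exp(-c_2\beta L^{D-2}).
\]
Moreover, every bad error satisfies $|\delta e|\ge c_2L^{D-2}$.
\end{theorem}
\begin{proof}
Reduce $e$ to $Y$, and let $\sigma$ be the resulting syndrome.
By Theorem~\ref{thm:local}(b) and \eqref{eq:params}, $\sigma$ is $w$-sparse with $w(z)\ge c_1\beta m_i$ at scale $\ell_i$.

\textbf{Step 1: Find witnesses for the cost.}
For a constant $C$ chosen below, put
\[
 \theta_i=c_1\beta-C\sum_{j=0}^i\frac{j+1}{d_j},\qquad\theta_{-1}=c_1\beta .
\]
The sum is bounded by Lemma~\ref{lem:inner}, so $\theta_i\ge c_1\beta/2$ when $\beta_2$ is large.
For every level-$i$ filling $\cF$ and integer $g\ge0$, we construct a fixed family $\cW(\cF,g)$ of sets of interior checks with two properties.
If $a(\cF)=g$, then $\sigma$ contains a member of the family, and
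\begin{equation}\label{eq:witness}
 \sum_{S\in\cW(\cF,g)}\exp(-w(S))\le\exp(-\theta_ig).
\end{equation}

Take $\cW(\cF,0)=\{\emptyset\}$, and take the empty family for other $g\notin[d_i,m_i]$.
For $g\in[d_i,m_i]$, include each own check as a singleton.
Also, for each tuple of costs $g_{\cF'}\le m_{i-1}$ of the subfillings with sum at least $g$, include all unions of one member from each $\cW(\cF',g_{\cF'})$.
Lemma~\ref{lem:cost} gives the first property.

A singleton contributes at most $\exp(-c_1\beta m_i)\le\exp(-\theta_{i-1}g)$ to \eqref{eq:witness}.
Subfillings have disjoint interiors, so by induction each tuple also contributes at most $\exp(-\theta_{i-1}g)$.
The number of singletons and tuples is at most
\[
 O(m_i^3n_i)+(m_i+1)^{bp^2}\le\exp(C(i+1)),
\]
which fixes $C$.
Since $g\ge d_i$, \eqref{eq:witness} follows.

\textbf{Step 2: Pass to $X$.}
A \emph{defect} is a violated skeleton check or a level-$r$ filling of nonzero cost.
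A skeleton check is its own witness.
Witnesses of different defects are disjoint, so their contributions to a union bound multiply.
By \eqref{eq:witness} and $d_r\ge m_r/100$, the set of defects is $\Omega(\beta m_r)$-sparse.

Say that a check of $X$ is \emph{hit} if some component of $\Gamma(e)$ violates it.
By Lemmas~\ref{lem:replace} and~\ref{lem:glue}, a hit check forces a defect in some $R_y$ with $y$ within graph distance $2$.
These candidate sets have size $L^{O(1)}$, and each defect lies in $O(1)$ of them.
As $m_r\ge4^r\gg\ln L$, Lemma~\ref{lem:transfer} shows that the set of hit checks is $\Omega(\beta m_r)$-sparse.
A bad error hits more than $\alpha^2N/4$ checks.
Therefore
\[
 \Pr[e\text{ is bad}]\le2^N\exp(-\Omega(\beta m_rN))\le\exp(-c_2\beta L^{D-2}).
\]

\textbf{Step 3: The worst case.}
Given a bad error $e_0$, let $e$ equal $e_0$ with probability $\exp(-\beta|\delta e_0|)$, and $0$ otherwise.
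Its syndrome is $\beta$-sparse, so the bound just proved gives $|\delta e_0|\ge c_2L^{D-2}$.
\end{proof}

\subsection{Energy Barrier, Distance and Memory Time}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Locality and dimension were shown above.
For the other claims, we attach a logical label to each good error.

For light $u,u'$, write $u\sim u'$ if $|u+u'|_B\le\alpha N$.
By \eqref{eq:sse}, this implies $|u+u'|_B\le\alpha N/2$, so $\sim$ is an equivalence relation.
The group $H^1(X)$ acts on its classes by translation.
The action is free, since by \eqref{eq:sse} a cocycle $c$ with $|c|_B\le\alpha N$ is a coboundary.
Choose one class in each orbit, and label every class by the element of $H^1(X)$ that carries the chosen class to it.

For good $e$, let $\lab(e)$ list the labels of the components of $\Gamma(e)$.
It has two properties:
\begin{itemize}
\item[(i)] for a cocycle $c$, we have $\lab(e+c)=\lab(e)+[\Gamma(c)]$;
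\item[(ii)] good errors that differ only in a cube of side $\varepsilon L$ have equal labels, by \eqref{eq:lipschitz}.
\end{itemize}

\textbf{Energy barrier.}
By (i), a nontrivial cocycle and $0$ have different labels.
By (ii), every walk between them visits a bad error.
So $\cE\ge c_2L^{D-2}$.

\textbf{Distance.}
Let $c$ be a nontrivial cocycle.
Tile space by cubes of side $\varepsilon L$ with a uniformly random offset.
There are $O(|c|)$ checks adjacent to $c$, and each has qubits in more than one cube with probability $O(1/L)$.
Fix an offset for which $O(|c|/L)$ checks do so.
The restriction of $c$ to any union of cubes can violate only these checks.
Now build $c$ one cube at a time.
By (i) and (ii), some intermediate error is bad.
Hence $c_2L^{D-2}=O(|c|/L)$, that is, $|c|=\Omega(L^{D-1})$.

\textbf{Memory time.}
In each sector, assign to a good syndrome $\sigma$ an error $e_\sigma$ with label $0$, which exists by (i).
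Decode bad syndromes arbitrarily.
As long as the syndromes of both sectors remain good, (ii) keeps the accumulated error at label $0$.
By (i), it then differs from the decoder's correction by a stabilizer.

By Lemma~\ref{lem:gibbs} and Theorem~\ref{thm:rare}, the Gibbs probability that either sector is bad is at most $2\exp(-c_2\beta L^{D-2})$.
The syndrome process is stationary, so it enters the bad set as often as it leaves it.
Its total jump rate is at most $3n$.
The failure probability at time $\tau$ is therefore at most
\begin{equation}\label{eq:fail}
 2(1+3n\tau)\exp(-c_2\beta L^{D-2}).
\end{equation}
Since $n=O(L^D)$, this gives $\tmem\ge\exp(c\beta L^{D-2})$ for all large $L$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tradeoff}]
Place $\lceil L/R\rceil^D$ copies of the size-$R$ code side by side.
Dimensions add, while distance and energy barrier are unchanged.
For the memory time, sum \eqref{eq:fail} over the copies.
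The factor $L^{O(1)}$ is absorbed for large $\beta$, because $R^{D-2}\ge\ln L$.
\end{proof}

\section{Localization of Multiscale Complexes}\label{sec:local}

It remains to prove Theorem~\ref{thm:local}.
This section uses only Section 2 and Definition~\ref{def:multi}, and $X$ now denotes an arbitrary complex.

\subsection{Thickening and Degree Reduction}

The \emph{$t$-thickening} is the replacement in which $R_x$ and $R_q$ are a path with vertices $1,\dots,t$, the set $R_z$ consists of these vertices, and all maps are inclusions.

\begin{lemma}\label{lem:thick}
Let $X'$ be the $t$-thickening of $X$ on an upward closed set $U$.
There is a reduction $\Phi$ from $X'$ to $X$ such that, for $z\in\delta\Phi(e)$:
\begin{itemize}
\item if $z\notin U$, then $\delta e$ contains the unique child of $z$;
\item if $z\in U$, then $\delta e$ contains at least $t$ children of elements within graph distance $2t$ of $z$.
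\end{itemize}
The value $\Phi(e)(q)$ depends only on children of elements within graph distance $O(t)$ of $q$.
\end{lemma}
\begin{proof}
Form $e'$ as in Lemma~\ref{lem:replace}, with all roots at $1$.
Each $R_x$ is a tree, so $e'_x=0$.
Define $u_1,\dots,u_t\in C^1(X)$ by $u_j(q)=e'_q(j)$, using the single value when $q\notin U$.
The syndrome of $e$ is $\delta u_j(z)$ at $(z,j)$, and is $u_j(q)+u_{j+1}(q)$ on the $j$th edge of $R_q$.
The linear reduction of Lemma~\ref{lem:replace} returns $u_1$.

Call $q$ \emph{disputed} if the values $u_j(q)$ are not all equal.
Such a qubit lies in $U$ and has a violated child.
Group the disputed qubits into clusters, connected through shared checks of grade $2$.
For a cluster with fewer than $t$ qubits, find the least $j$ such that $\delta u_j$ vanishes on all checks adjacent to the cluster.
If there is one, let $\Phi(e)=u_j$ on that cluster.
Everywhere else, let $\Phi(e)=u_1$.
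This rule has the stated range.
The difference $\Phi(e)+u_1$ depends only on the syndrome and vanishes with it, so $\Phi$ is a reduction.

Let $z\in\delta\Phi(e)$.
It touches at most one cluster.
If it touches none, as happens when $z\notin U$, then all its children are violated.
If it touches a cluster with at least $t$ qubits, then $t$ of them lie within distance $2t$, and each has a violated child.
If it touches a smaller cluster, then no suitable $j$ existed.
In that case, for every $j$, some $(z',j)$ with $z'$ adjacent to the cluster is violated.
\end{proof}

The radius $2t$ is harmless if we subdivide first.

\begin{lemma}\label{lem:ball}
Apply $T$-subdivision on a set containing the ball of radius $5$ about $y$.
A path of length less than $T/3$ that starts at a child of $y$ visits only children of elements within distance $4$ of $y$.
\end{lemma}
\begin{proof}
Represent each child by a vertex of its cell.
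At the start, $\lambda_v\ge1/3$ for some $v\ge y$.
A step between subdivided elements changes $\lambda_v$ by at most $1/T$.
By induction, $\lambda_v$ stays positive, so each parent $y'$ on the path satisfies $y'\le v$.
Thus $y'$ is within distance $4$ of $y$, and the next parent is again subdivided.
\end{proof}

\begin{lemma}[Degree reduction]\label{lem:degree}
Every complex has a replacement with the following properties when applied on an upward closed set $U$.
A child of an element of $U$ has at most $12$ outgoing arrows.
Every child has at most $4$ more incoming arrows than its parent.
The size of $R_y$ is bounded in terms of the degrees of the elements $y'\ge y$.
\end{lemma}
\begin{proof}
Let $R_z$ be a point.
Let $R_q$ be a path whose vertices are the checks $z$ with $q\to z$.
An element with no outgoing arrow gets a point.

For $x$, take the disjoint union of the paths $R_q$ with $x\to q$.
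Each $z$ occurs in an even number of them.
Pair its occurrences and identify each pair, which ensures the second requirement for a replacement.
Join the components in a chain by new edges, obtaining a connected graph $G$ of degree at most $6$.

Choose a basis $\gamma_1,\dots,\gamma_h$ of simple cycles of $G$.
Let $R_x$ be $G\times[0,h]$ with a disc attached along each $\gamma_j\times\{j\}$, and with the paths $R_q$ in $G\times\{0\}$.
Then $H^1(R_x)=0$.
Triangulate each disc in a zigzag, adding at most two edges per vertex; a cycle of length two keeps a single $2$-cell.
Every cell of $R_x$ has at most $4$ facets, is a facet of at most $10$ cells, and lies in at most two paths $R_q$.
The bounds follow.
\end{proof}

The \emph{transposed} version of an operation applies it to $X^T$ and transposes back.
This exchanges the two sectors, and exchanges incoming with outgoing arrows.
An element that undergoes degree reduction and then transposed degree reduction has descendants of degree at most $16+12=28$.

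\subsection{Proof of Theorem~\ref{thm:local}}

\begin{proof}
We may assume $A\ge2$.
Let $t$ be a large integer and $s=t^{10}$.
Constants in $O(\cdot)$ and $\Omega(\cdot)$ depend only on $A$ and $D$, while those in $O_s(\cdot)$ and $\Omega_s(\cdot)$ may also depend on $s$.
We choose $t$ first, and then the constants $M_0$, $\beta_1$ and $c_1$ below.

The \emph{height} of an element of $Y$ is $h(y)=\log_s\ell(y)\ge0$.
Children inherit the height of their parent.
Adjacent children have equal or adjacent parents.
So if $s\ge A^{10^4}$, heights change by at most $0.01$ over graph distance $100$ in every complex we construct.
To apply an operation \emph{above height $a$} means to apply it on the upward closure of $\{h\ge a\}$, taken in the transposed complex for a transposed operation.

\textbf{Step 1: Define the rounds.}
Let $J=\lceil\log_s\ell_{\max}\rceil+1$ and $Y_J=Y$.
For $j=J-1,\dots,0$, round $j$ turns $Y_{j+1}$ into $Y_j$ as follows.
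\begin{enumerate}
\item Move each element of height at least $j$ by an independent uniform vector in $[0,s^{j+1}]^D$.
\item Apply $4s$-subdivision above height $j-0.2$. Extend the positions affinely to the order complex, and put each child at a vertex of its cell.
\item Apply $t$-thickening and then transposed $t$-thickening, both above height $j$.
\item Apply degree reduction and then transposed degree reduction, both above height $j-0.4$.
\end{enumerate}
In items 3 and 4, children keep the position of their parent.
The random vectors affect only positions, and not the complex.

Call an element of $Y_j$ \emph{active} if its height is at least $j-0.7$.
Put $M_j=M_0s^{j(D-9/4)}$.
We maintain four invariants.
\begin{itemize}
\item[(I1)] Elements of height below $j-0.5$ are as in $Y$, with the same neighbors and positions.
\item[(I2)] All degrees are $O(1)$.
\item[(I3)] Adjacent elements are within distance $2As^j$.
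\item[(I4)] Each cube of the $s^j$-grid contains at most $M_j$ active elements.
\end{itemize}
They hold for $Y_J$, which has no active elements.
In $Y_0$ every element is active.
So $\wh Y=Y_0$ is geometrically local after its positions are rounded to $\ZZ^D$.

\textbf{Step 2: Check degrees and lengths.}
Invariant (I1) is immediate.
Elements of height at least $j-0.3$ undergo both degree reductions, and end with degree at most $28$.
Near lower elements, the complex still agrees with $Y$ before item 4, so their final degrees are bounded in terms of $A$.
This proves (I2), with a bound independent of $j$ and $s$.

After item 1, each simplex of the order complex has diameter at most $2(2A+1)s^{j+1}$.
Its pieces therefore have diameter at most $2As^j$, which covers arrows between subdivided elements.
Any other arrow has an endpoint $y$ of height below $j-0.2$.
Its other endpoint lies in the convex hull of the elements within graph distance $2$ of $y$.
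These have their original positions and have scale at most $s^j$.
So (I3) follows from (M2).

\textbf{Step 3: Check the density.}
Call an element \emph{deep} in round $j$ if its height is at least $j+0.3$.
The deep elements of $Y_{j+1}$ are exactly its active ones.
Near them every operation is applied in full, so degrees stay $O(1)$ throughout the round.
Each has $O(s^2)$ children in item 2, and each of these has $O(t^2)$ descendants in $Y_j$.

Fix a cube of the $s^j$-grid.
Descendants lie within $O(s^{j+1})$ of their ancestors in $Y_{j+1}$.
Active elements of $Y_j$ that are not deep descend from original elements with scale between $s^{j-1}$ and $s^{j+1}$.
Each such element has $O_s(1)$ descendants.
By (M3), they contribute $O_s(s^{j(D-9/4)})$ elements to the cube.
This is at most $M_j/2$ for large $M_0$.

By (I4) for $Y_{j+1}$, only $O(M_{j+1})$ deep ancestors can contribute.
Each of their children in item 2 has a barycentric coordinate of at least $1/3$, so it lands in the cube with probability at most $(3/s)^D$.
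The expected number of deep elements in the cube is
\[
 O(M_{j+1}s^{2-D}t^2)=O(s^{-1/20}M_j)\le M_j/4
\]
for large $t$.
This number depends on $O_s(M_j)$ independent vectors, each of which changes it by $O_s(1)$.
By McDiarmid's inequality, it exceeds $M_j/2$ with probability at most $\exp(-\Omega_s(M_j))$.
Each such event shares random vectors with $O_s(1)$ others.
For large $M_0$, the Lov\'asz local lemma gives an outcome that avoids all of them.
Fixing this outcome proves (I4).

\textbf{Step 4: Follow a violation through one round.}
Fix a sector, and reduce $Y_j$ to $Y_{j+1}$ through the five replacements.
Use Lemma~\ref{lem:thick} for the thickening that belongs to this sector, and Lemma~\ref{lem:replace} for the other four.

For a check $z$ of $Y_{j+1}$ with $h(z)<j-0.5$, put $N(z)=\{z\}$.
The reductions leave its syndrome bit unchanged.
For any other check $z$, let $N(z)$ be the checks of $Y_j$ that descend from the ball of radius $10$ about $z$.
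We claim that a violation of $z$ forces a violation in $N(z)$, and forces $\Omega(t)$ of them if $z$ is deep.

Trace the violation through the operations in order.
Lemma~\ref{lem:replace} moves its ancestor by graph distance at most $2$ in at most two of the four cases, and does not move it in the others.
At the thickening, either the check is outside the thickened set and stays violated, or we obtain $t$ violations over a ball of radius $2t$.
In the latter case the check has height at least $j-0.01$, so its surroundings were subdivided.
As $2t<4s/3$, Lemma~\ref{lem:ball} shows that the ancestor in $Y_{j+1}$ moves by at most $4$.
Hence we end in $N(z)$.
If $z$ is deep, the case with $t$ violations occurs.
In each later operation, one violation accounts for only $O(1)$ earlier ones, because degrees are $O(1)$.
This proves the claim.

\textbf{Step 5: Track the sparsity.}
We show by induction that the syndrome on $Y_j$ is sparse with weight $\beta t^{j/2}$ on active checks, and $c_1\beta\ell(z)^{1/20}$ on the others.
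For $j=0$ this is the hypothesis.
Apply Lemma~\ref{lem:transfer} to a check $z$ of $Y_{j+1}$.

If $h(z)<j-0.7$, then $N(z)=\{z\}$ and $z$ lies in no other set $N(z')$.
Its weight is unchanged.

Otherwise $N(z)$ consists of $O_s(1)$ active checks of $Y_j$, and by (I2) each lies in $O(1)$ of the sets.
For $\beta\ge\beta_1$, the new weight is $\Omega(\beta t^{j/2})$ times the number of forced violations.
For deep $z$ this is $\Omega(t)\beta t^{j/2}\ge\beta t^{(j+1)/2}$, as $t$ is large.
For the remaining $z$ we have $\ell(z)^{1/20}\le t^{(j+1)/2}$, so the weight is at least $c_1\beta\ell(z)^{1/20}$ for small $c_1$.

At $j=J$ we obtain (b).
Finally, round $j$ moves elements by $O_s(s^j)$, and its reductions have spatial range $O_s(s^j)$.
These lengths sum to $O_s(\ell_{\max})$, which gives (a) and the location of $\wh Y$.
\end{proof}

\appendix
\section{Upper Bounds on Energy Barrier and Memory Time}\label{sec:upper}

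The following bound combines the arguments of \cite{BT,BPT} with a canonical path estimate in the style of \cite{Tem}.
The lifetime bound $\ln\tmem=O(L^{D-2})$ is due to Yuan \cite[Appendix C]{Yalm}.

\begin{theorem}
Consider a geometrically local code with $k\ge1$ in a box of side $L$, and let $R=\min\{L,(L^D/k)^{1/2}\}$.
Then $\cE=O(R^{D-2})$.
If $\beta$ is fixed and all bath rates are bounded below by a positive constant, then also $\ln\tmem=O(R^{D-2})$.
\end{theorem}
\begin{proof}
Call a region correctable if it supports no nontrivial logical operator.
We use three facts from \cite{BT,BPT}.
\begin{itemize}
\item A union of correctable regions is correctable if no check meets two of them.
\item If two disjoint regions are correctable, then at least $k$ qubits lie outside both.
\item A logical operator can be removed from a correctable region by multiplying it by checks that meet the region.
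\end{itemize}

Let $R_0\le L$ be the least side of a cube that is not correctable.
We claim that $R_0=O(R)$.
This is clear if $R_0=O(1)$.
Otherwise, tile space by cubes of side $R_0/4$, and remove a constant-width neighborhood of the faces of codimension two.
What remains splits into cube interiors and thickened facets.
Each piece is correctable.
For suitable constant widths, no check meets two pieces of the same kind.
Hence $k=O(L^D/R_0^2)$, which proves the claim.

Take a nontrivial logical operator in a cube of side $R_0$, and remove it from the concentric cube of side $R_0-2$.
The result $c$ lies in a shell of constant thickness.
Apply its single-qubit factors in increasing order of the sum of their coordinates, giving partial errors $0=c_0,c_1,\dots,c_m=c$ with $m=O(R^D)$.
A check violated by $c_i$ is near both the shell and a diagonal hyperplane, so there are $O(R^{D-2})$ such checks.
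Either the bit-flip part or the phase part of $c$ is nontrivial, and the bound on $\cE$ follows.

Now run the bath on Pauli errors, started from their Gibbs measure $\mu$.
Let $\mathcal D$ be its Dirichlet form.
The functions with $f(e+c)=-f(e)$ form an invariant subspace.
Since $\mu(e)\le\exp(O(R^{D-2}))\,\mu(e+c_i)$, every such function satisfies
\[
 4\,\mathbb E_\mu f^2\le m\sum_{i=1}^m\mathbb E_\mu\big(f(e+c_i)-f(e+c_{i-1})\big)^2\le\exp(O(R^{D-2}))\,\mathcal D(f).
\]
So autocorrelations in this subspace decay at a rate $\gamma\ge\exp(-O(R^{D-2}))$.

Given a decoder, fix a logical operator that anticommutes with $c$.
Let $f(e)=\pm1$ record whether it commutes with $e+e_\sigma$, where $\sigma$ is the syndrome of $e$.
This function lies in the subspace, and the memory fails whenever its initial and final values differ.
The failure probability at time $\tau$ is therefore at least $(1-\exp(-\gamma\tau))/2$.
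Hence $\tmem\le1/\gamma$.
\end{proof}

\end{document}
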